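\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\rint}{\operatorname{rint}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\bv}[1]{\mathbf{#1}}
\newcommand{\sect}[1]{\vspace{0.6cm}\noindent{\Large\bf #1}\par\medskip\noindent}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1.} {\it #2}\par}
\newcommand{\pf}{\medskip\noindent{\bf Proof.} }
\newcommand{\done}{\hfill$\Box$\par}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\LARGE\bf Dense Orthogonal Systems of Exponentials}

\medskip
\centerline{\LARGE\bf on Convex Bodies}

\bigskip\bigskip
\centerline{\begin{minipage}{12.5cm}
{\bf Abstract.} We prove that Fuglede's conjecture for convex bodies needs only a fixed fraction of a basis: {\it If a convex body $K$ in $\E^n$ carries an orthogonal system of exponentials of density greater than $\frac12\vol(K)$, then $K$ is a parallelohedron.} For zonotopes, and for all convex bodies in $\E^3$, the constant $\frac12$ can be lowered to $\frac13$. In the plane the best constant is $\frac15$, and the domains which attain it are the octagons and decagons that form fivefold lattice tilings.
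\end{minipage}}

\sect{1. Introduction}
Throughout, $K$ is a convex body in $\E^n$, $n\ge2$, and $e_\lambda(\bv x)=\exp(2\pi i\langle\lambda,\bv x\rangle)$. A set $\Lambda\subset\E^n$ is an {\it orthogonal set} for $K$ if the functions $e_\lambda$, $\lambda\in\Lambda$, are pairwise orthogonal in $L^2(K)$. If they are also complete, then $\Lambda$ is a {\it spectrum} and $K$ is {\it spectral}. For a lattice $L$, the family $K+L$ is a {\it $k$-fold lattice tiling} if almost every point lies in exactly $k$ of its members. We write $\tau^*(K)$ for the least such $k$ over all lattices, with $\tau^*(K)=\infty$ if there is none. The bodies with $\tau^*(K)=1$ are the {\it parallelohedra}.

In 1974, Fuglede \cite{fugl} conjectured that a set is spectral exactly when it tiles the space by translations. For general sets this was disproved by Tao \cite{tao}. For convex bodies the answer came in stages. In 2000, Kolountzakis \cite{kol00} showed that a spectral convex body is centrally symmetric. The planar case was settled by Iosevich, Katz and Tao \cite{ikt} in 2003, and the case of three-dimensional polytopes by Greenfeld and Lev \cite{gl17} in 2017. Finally, Lev and Matolcsi \cite{lm} proved that {\it every spectral convex body is a parallelohedron}.

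Incomplete systems are tied in the same way to multiple tilings. Let $C=[0,1]^n$ and define
$$d(\Lambda)=\limsup_{r\to\infty}\ \max_{\bv z\in\E^n}\frac{\card\,(\Lambda\cap(rC+\bv z))}{r^n},\qquad \rho(K)=\sup_\Lambda\frac{d(\Lambda)}{\vol(K)},$$
where $\Lambda$ runs over the orthogonal sets for $K$. One always has $\rho(K)\le1$, and a spectrum gives equality. By expanding $\sum_{\bv y\in L}1_K(\bv x-\bv y)$ in a Fourier series, one sees that $K+L$ is a multiple tiling if and only if the dual lattice $L^*$ is an orthogonal set for $K$. The multiplicity is then $\vol(K)/d(L^*)$. Hence
$$\rho(K)\ge 1/\tau^*(K).\eqno(1)$$

On the tiling side there is a gap. Yang and Zong \cite{yz1,yz2} found that a convex domain which is not a parallelohedron cannot tile the plane by translations with multiplicity two, three or four, while multiplicity five does occur. Han, Sriamorn, Yang and Zong \cite{hsyz} obtained the same gap in $\E^3$ by counting the tiles in the {\it adjacent wheels} around an edge.

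On the side of orthogonal sets less is known. A theorem of Kolountzakis \cite{kol16} shows that $\rho(K)=1$ forces $K$ to be spectral. Together with \cite{lm}, it gives $\rho(K)<1$ for each $K$ that is not a parallelohedron, but no bound that is uniform in $K$. Greenfeld and Lev \cite[Section 5]{gl20} showed that a convex polytope with a relatively dense orthogonal set is centrally symmetric and has centrally symmetric facets, and that smooth symmetric convex bodies have no such sets. This leaves the following question, which we have not seen treated before: {\it how dense can an orthogonal set be on a convex body which does not tile?} We answer it exactly in the plane, and up to an absolute factor in every dimension.

\stat{Theorem 1}{In every dimension, a convex body $K$ with $\rho(K)>\frac12$ is a parallelohedron.}

\stat{Theorem 2}{Let $K$ be a zonotope in $\E^n$ or any convex body in $\E^3$. If $\rho(K)>\frac13$, then $K$ is a parallelohedron.}

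\stat{Theorem 3}{Let $K$ be a convex domain in $\E^2$. If $\rho(K)>\frac15$, then $K$ is a parallelogram or a centrally symmetric hexagon. One has $\rho(K)=\frac15$ if and only if $\tau^*(K)=5$. All other convex domains satisfy $\rho(K)\le\frac16$.}

\stat{Theorem 4}{If $\rho(K)>0$, then $K$ is a centrally symmetric polytope with centrally symmetric facets. If it has a belt of $2m$ facets, then $\rho(K)\le1/\lfloor m/2\rfloor$. If in addition it is a zonotope, then $\rho(K)\le1/(2\lfloor m/2\rfloor-1)$.}

\medskip
Theorem 1 contains the theorem of Lev and Matolcsi, which is not used in the proof. By (1), the product of a cube and a domain with $\tau^*=5$ shows that no constant below $\frac15$ is possible in any dimension. We do not determine the best constant for $n\ge3$.

The proofs replace an orthogonal set by a tiling with real weights in which one tile is heavy, and then apply the wheel count of \cite{yz2,hsyz} to these weights. The passage to a weighted tiling is a variant of the weak tilings of \cite{lm}; see also \cite{klm}.

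\sect{2. Some Known Results}
We collect here the geometric facts that will be quoted. The interior and the relative interior of a set are denoted by $\inter$ and $\rint$.

\stat{Lemma 1 (Minkowski, see \cite[Section 18.2]{grub})}{A convex polytope is centrally symmetric if and only if each of its facets has an opposite parallel facet of the same volume.}

\medskip\noindent
{\bf Definition 1.} Suppose that a convex polytope $P$ and all its facets are centrally symmetric, and let $G$ be an $(n-2)$-dimensional face. The facets of $P$ parallel to $G$ form the {\it belt} of $G$. For $n=2$ there is one belt, consisting of all the edges.

\stat{Lemma 2 (Venkov \cite{venk}, McMullen \cite{mcmu})}{A convex body is a parallelohedron if and only if it is a centrally symmetric polytope, its facets are centrally symmetric, and all its belts have four or six facets.}

\medskip
A {\it zonotope} is a finite Minkowski sum of segments. A boundary point of $K$ is {\it regular} if $K$ has only one supporting hyperplane there.

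\stat{Lemma 3 (see \cite[Sections 2.2 and 3.5]{schn})}{A convex body is the intersection of its supporting half-spaces at regular points. A three-dimensional convex polytope with centrally symmetric facets is a zonotope.}

\stat{Lemma 4 (Yang and Zong \cite{yz1,yz2})}{If a convex domain $K$ is neither a parallelogram nor a centrally symmetric hexagon, then $\tau^*(K)\ge5$. Equality occurs, and it occurs only for certain octagons and decagons.}

\sect{3. Some Properties of Orthogonal Sets}
In this section $\Lambda$ is an orthogonal set for $K$ with $d(\Lambda)=\delta\vol(K)>0$. Since the Fourier transform of $1_K$ is continuous and nonzero at the origin, all orthogonal sets for $K$ are separated by one positive constant. We fix cubes $r_jC+\bv z_j$, with $r_j\to\infty$, such that the sets $\Lambda_j=\Lambda\cap(r_jC+\bv z_j)$ have $N_j$ points and $N_j/r_j^n\to d(\Lambda)$.

\stat{Lemma 5}{There is a locally finite positive measure $\nu$ such that $\nu(\{\bv o\})\ge\delta$ and
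$$\nu(\bv x-K)=1\quad\text{for almost all }\bv x.\eqno(2)$$}

\pf Put $f_j=\sum_{\lambda\in\Lambda_j}e_\lambda$ and $d\nu_j=|f_j|^2\,d\bv x/(N_j\vol(K))$. The exponentials are orthogonal on every set $\bv x-K$, so $\nu_j(\bv x-K)=1$ for all $\bv x$. Thus a subsequence of $\nu_j$ converges vaguely to a measure $\nu$. Integrating the last identity against continuous functions of compact support and passing to the limit gives (2).

Let $\eta>0$. There is a compactly supported function $\psi$ with $\int|\psi|^2\le1+\eta$ and $\operatorname{Re}\int\psi e_\xi\ge1$ for all $\xi\in C$. To get one, truncate the Fourier transform of a smooth function that is slightly larger than $1$ on $C$ and vanishes outside a small neighbourhood of $C$. Let $\psi_j(\bv x)=r_j^n\psi(r_j\bv x)e_{-\bv z_j}(\bv x)$. Then $\operatorname{Re}\int\psi_jf_j\ge N_j$. If $B$ is a closed ball centred at $\bv o$, then $\psi_j$ is supported in $B$ for large $j$, and the Cauchy--Schwarz inequality yields
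$$N_j^2\le(1+\eta)\,r_j^n\int_B|f_j|^2.$$
Hence $\nu(B)\ge\delta/(1+\eta)$. As $B$ and $\eta$ are arbitrary, $\nu(\{\bv o\})\ge\delta$. \done

\medskip
We regard $\nu$ as assigning weights to the tiles $K+\bv y$. For $\bv q\in K$ let
$$T(\bv q)=\{\bv u:\ \bv q+\varepsilon\bv u\in K\text{ for some }\varepsilon>0\},$$
and for $\bv q\notin K$ let $T(\bv q)=\emptyset$.

\stat{Lemma 6}{For every point $\bv v$,
$$\int 1_{T(\bv v-\bv y)}(\bv u)\,d\nu(\bv y)=1\quad\text{for almost all }\bv u.\eqno(3)$$}

\pf By (2), almost every $\bv u$ satisfies $\int1_K(\bv v-\bv y+\bv u/j)\,d\nu(\bv y)=1$ for all positive integers $j$. Since $K$ is closed and convex, the integrand tends to $1_{T(\bv v-\bv y)}(\bv u)$ for each $\bv y$. Dominated convergence gives (3). \done

\medskip
The next proof adapts \cite[Section 4]{lm}, where the atom has mass one.

\stat{Lemma 7}{The body $K$ is a polytope.}

\pf Let $\bv p$ be a regular point with outer unit normal $\bv w$, and let $S$ be the face of $K$ with outer normal $-\bv w$. We first show that
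$$\nu(\bv p-S)\ge\delta.\eqno(4)$$
Write $T_{\bv y}=T(\bv p-\bv y)$. For $\bv u\in\bv w^\perp$, convexity guarantees the existence of
$$J_{\bv y}(\bv u)=\lim_{s\to0+}\big(1_{T_{\bv y}}(\bv u+s\bv w)-1_{T_{\bv y}}(\bv u-s\bv w)\big).$$
By (3) and Fubini's theorem, $\int J_{\bv y}(\bv u)\,d\nu(\bv y)=0$ for almost all $\bv u\in\bv w^\perp$. So the mean value $I(\bv y)\in[-1,1]$ of $J_{\bv y}$ over the unit ball of $\bv w^\perp$ satisfies $\int I\,d\nu=0$.

Since $\bv p$ is regular, $I(\bv o)=-1$. If $T_{\bv y}$ is empty or its interior meets $\bv w^\perp$, then $I(\bv y)=0$. If $T_{\bv y}\subset\{\bv u:\langle\bv u,\bv w\rangle\le0\}$, then $I(\bv y)\le0$. In the remaining case $T_{\bv y}$ lies in the opposite half-space, which means $\bv y\in\bv p-S$. This proves (4).

Let $\bv p'$ be a regular point with normal $\bv w'\ne\bv w$, and define $S'$ accordingly. A common point $\bv p-\bv q$ of $\bv p-S$ and $\bv p'-S'$, with $\bv q\in S$, would maximize $\langle\cdot,\bv w'\rangle$ on $K-K$. Then $\bv w'$ would be a second outer normal at $\bv p$, which is impossible. So these subsets of $K-K$ are disjoint, and by (4) there are at most $\nu(K-K)/\delta$ normals at regular points. By Lemma 3, $K$ is a polytope. \done

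\medskip
From now on we write $P$ for $K$. For a convex polytope $\Phi$ of any dimension, let $\sigma_\Phi(\xi)$ be the integral of $e_\xi$ over $\Phi$ with respect to volume in its affine hull, and let $\sigma_\emptyset=0$. For a unit vector $\bv w$ parallel to $\Phi$, let $\Phi^{\bv w}$ be the facet of $\Phi$ with outer normal $\bv w$, or the empty set if there is none. The divergence theorem reads
$$2\pi i\langle\xi,\bv w\rangle\,\sigma_\Phi(\xi)=\sum_J\langle\bv w,\bv n_J\rangle\,\sigma_J(\xi),\eqno(5)$$
where $J$ runs over the facets of $\Phi$ and $\bv n_J$ is the outer unit normal of $J$.

Letting frequencies tend to infinity along a normal is the method of \cite{kp,gl17,gl20}. We combine it with recurrence, so that no density is lost.

\stat{Lemma 8}{The polytope $P$ and all its facets are centrally symmetric. If $P$ is centred at $\bv o$, then it has an orthogonal set $\Gamma$ with $d(\Gamma)\ge d(\Lambda)$ such that
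$$\sigma_F(\xi)=\sigma_{-F}(\xi)\quad\text{for all facets }F\text{ and all }\xi\in\Gamma-\Gamma.\eqno(6)$$}

\pf Let $\mathcal X$ be the family of all orthogonal sets for $P$, the empty set included. Identify its members with their counting measures. In the vague topology $\mathcal X$ is compact and metrizable, and translations act on it continuously. Let $\mu$ be a weak accumulation point of the distributions of $\Lambda-\bv z$, where $\bv z$ is uniformly distributed in $r_jC+\bv z_j$. Then $\mu$ is a translation-invariant probability measure, and the mean of $\card(\Gamma\cap rC)$ under $\mu$ is $d(\Lambda)r^n$. By Fatou's lemma applied to the bounded quantities $\card(\Gamma\cap rC)/r^n$, the sets $\Gamma$ with $d(\Gamma)\ge d(\Lambda)$ have positive $\mu$-measure.

\smallskip\noindent
{\bf Claim.} {\it Let $S=\sum_i\epsilon_i\sigma_{\Phi_i}$ be a finite sum with $\epsilon_i=\pm1$, and let the unit vector $\bv w$ be parallel to every $\Phi_i$. If $S$ vanishes on $(\Gamma-\Gamma)\setminus\{\bv o\}$ for almost all $\Gamma$, then
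$$S'=\sum_i\epsilon_i\big(\sigma_{\Phi_i^{\bv w}}-\sigma_{\Phi_i^{-\bv w}}\big)$$
vanishes on $\Gamma-\Gamma$ for almost all $\Gamma$.}

\smallskip
Let $\bv b\in\mathbb R^N$ list the constant values of $\langle\bv w,\cdot\rangle$ on the nonempty faces $\Phi_i^{\pm\bv w}$. Apply the Poincar\'e recurrence theorem to the map $(\Gamma,\theta)\mapsto(\Gamma-\bv w,\theta+\bv b)$ on $\mathcal X\times(\mathbb R/\Z)^N$. For almost every $\Gamma$ it provides integers $s_j\to\infty$ with $\Gamma-s_j\bv w\to\Gamma$ and $s_j\bv b\to\bv o$ modulo $\Z^N$.

Let $\xi=\lambda-\lambda'$ with $\lambda,\lambda'\in\Gamma$, possibly equal. Choose $\lambda_j\in\Gamma$ with $\lambda_j-s_j\bv w\to\lambda$. Then $\xi_j=\lambda_j-\lambda'=\xi+s_j\bv w+o(1)$, and $S(\xi_j)=0$ for large $j$. If $J$ is a facet of $\Phi_i$ with $\bv n_J\ne\pm\bv w$, then $\bv w$ has a nonzero component along $J$, so $\sigma_J(\xi_j)\to0$ by the Riemann--Lebesgue lemma. If $\bv n_J=\pm\bv w$, then $\sigma_J(\xi_j)\to\sigma_J(\xi)$ by the choice of $s_j$. By (5),
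$$0=2\pi i\langle\xi_j,\bv w\rangle S(\xi_j)\longrightarrow S'(\xi),$$
which proves the claim.

\smallskip
Apply the claim to $S=\sigma_P$ and to each facet normal $\bv w$ of $P$. For almost all $\Gamma$ we obtain $\sigma_{P^{\bv w}}=\sigma_{P^{-\bv w}}$ on $\Gamma-\Gamma$. Taking $\Gamma$ nonempty and $\xi=\bv o$, we see from Lemma 1 that $P$ is centrally symmetric. A translation of $P$ does not change its orthogonal sets, so we may assume $P=-P$. Then (6) holds for almost all $\Gamma$, and in particular for some $\Gamma$ with $d(\Gamma)\ge d(\Lambda)$.

Finally, apply the claim to $S=\sigma_F-\sigma_{-F}$ and to a facet normal $\bv w$ of $F$. Since $(-F)^{\bv w}=-F^{-\bv w}$, it gives
$$0=S'(\bv o)=2\big(\vol(F^{\bv w})-\vol(F^{-\bv w})\big).$$
By Lemma 1, $F$ is centrally symmetric. \done

\sect{4. Weighted Adjacent Wheels}
Let $P$, $\delta$ and $\nu$ be as above. Fix an $(n-2)$-dimensional face of $P$, let $W$ be the linear subspace parallel to it, and let $\pi$ be the projection along $W$ onto a plane.

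Reflecting successively in the centres of the facets of the belt shows that $Q=\pi(P)$ is a centrally symmetric $2m$-gon, whose edges are the images of the belt facets $F_1,\ldots,F_{2m}$ and whose vertices are the images of the $(n-2)$-dimensional faces $G_j=F_{j-1}\cap F_j$. We number them counterclockwise and read indices modulo $2m$. The only faces whose direction spaces contain $W$ are $P$, the $F_j$ and the $G_j$.

Let $\bv a_j=\pi(G_{j+1})-\pi(G_j)$, so that $\bv a_{j+m}=-\bv a_j$. The tangent cone of $Q$ at the vertex $\pi(G_j)$ is the angle $C_j$ swept counterclockwise from $\bv a_j$ to $\bv a_{j+m-1}$. The tangent cone along the edge $\pi(F_j)$ is the half-plane $H_j$ swept from $\bv a_j$ to $\bv a_{j+m}$.

\medskip\noindent
{\bf Definition 2.} A point $\bv v$ is {\it proper} if $\nu(\bv v-\Phi)=0$ for every face $\Phi$ of $P$ whose direction space does not contain $W$. For such a point, put
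$$\alpha_j(\bv v)=\nu(\bv v-\rint G_j),\quad\beta_j(\bv v)=\nu(\bv v-\rint F_j),\quad\varphi(\bv v)=\nu(\bv v-\inter P).$$

\medskip
Each translate of such a face $\Phi$ meets a translate of $W$ in a set of $(n-2)$-dimensional measure zero. By Fubini's theorem, almost all points of any translate of $W$ are proper. For $n=2$ every point is proper. The numbers $\alpha_j$ and $\beta_j$ take the place of the numbers of E-type and F-type pieces in \cite{hsyz}.

At a proper point, (3) becomes the planar identity
$$\varphi+\sum_{j=1}^{2m}\alpha_j1_{C_j}+\sum_{j=1}^{2m}\beta_j1_{H_j}=1\quad\text{almost everywhere}.\eqno(7)$$
The weights need not be integers, so integrality arguments are not available. The following inequality replaces them.

\stat{Lemma 9}{If $\bv v$ is a proper point in $\rint G_i$ for some $i$, then for every $j$
$$\alpha_j(\bv v)+\alpha_{j+1}(\bv v)+\beta_j(\bv v)\ge\delta.\eqno(8)$$}

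\pf When a direction turns counterclockwise past $\bv a_j$, it enters $C_j$ and $H_j$ and leaves $C_{j+m+1}$ and $H_{j+m}$. So (7) gives
$$\alpha_j+\beta_j=\alpha_{j+m+1}+\beta_{j+m}.\eqno(9)$$
Adding the equations (9) for $j$ and $j+m$ shows that $\kappa=\alpha_j+\alpha_{j+m}$ does not depend on $j$. The tile $P+\bv o$ gives $\kappa\ge\alpha_i\ge\delta$. Adding $\alpha_{j+1}$ to both sides of (9), we get
$$\alpha_j+\alpha_{j+1}+\beta_j=\kappa+\beta_{j+m}\ge\delta.$$
\done

\medskip
Now let $P$ be a zonotope. Among its generating vectors and their negatives, consider those $\bv u$ for which $\pi(\bv u)$ is a positive multiple of $\bv a_j$. Let $\bv g_j$ be their sum and $R_j$ the sum of the segments $[\bv o,\bv u]$. Then $\pi(\bv g_j)=\bv a_j$, $\bv g_{j+m}=-\bv g_j$, and
$$G_{j+1}=G_j+\bv g_j,\qquad F_j=G_j+R_j,\qquad P=G_j+R_j+\cdots+R_{j+m-1}.\eqno(10)$$
The following is a form of \cite[Corollary 1]{hsyz} valid in any dimension.

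\stat{Lemma 10}{Let $P$ be a zonotope and $j<i<j+m-1$. If $\bv x\in\rint G_j\cup\rint F_j$, then $\bv x+\frac12\bv g_i\in\inter P$.}

\pf By (10), $F_j+[\bv o,\bv g_i]\subset P$. Thus $P$ contains $\bv x+\frac12\bv g_i$ together with a neighbourhood of this point in the directions of $W$. Any facet through the point would therefore belong to the belt. But $\bv a_i$ is interior to $C_j$ and to $H_j$, and $\pi(\bv x)+\bv a_i\in Q$, so $\pi(\bv x)+\frac12\bv a_i\in\inter Q$. Hence no facet contains the point. \done

\sect{5. Proofs of the Theorems}
We keep the notation of Sections 3 and 4. In particular, $P$ has an orthogonal set of density $\delta\vol(P)>0$ and a belt of $2m$ facets. Put $s=\lfloor m/2\rfloor-1$, so that $2s\le m-2$.

\stat{Lemma 11}{We have $(s+1)\delta\le1$.}

\pf Take a proper point $\bv v\in\rint G_1$. The directions between $\bv a_{m-1}$ and $\bv a_m$ lie in $C_j$ and in $H_j$ for all $1\le j\le m-1$. By (7) and (8),
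$$1\ge\alpha_1+\sum_{k=1}^{s}(\alpha_{2k}+\alpha_{2k+1}+\beta_{2k})\ge(s+1)\delta.$$
\done

\stat{Lemma 12}{If $P$ is a zonotope, then $(2s+1)\delta\le1$.}

\pf We may assume $m\ge4$, since otherwise $s=0$ and Lemma 11 applies. Choose $\bv v\in\rint G_1$ such that both $\bv v$ and $\bv v'=\bv v+\bv g_1\in\rint G_2$ are proper. Their midpoint $\bv z$ lies in $F_1$. Write $U_j=\rint G_j\cup\rint G_{j+1}\cup\rint F_j$ and
$$Y=\bigcup_{k=1}^s(\bv v-U_{1-2k}),\qquad Y'=\bigcup_{k=1}^s(\bv v'-U_{m+1-2k}).$$
Each of these is a disjoint union, so $\nu(Y)\ge s\delta$ and $\nu(Y')\ge s\delta$ by (8).

The indices $j$ of the faces used in $Y$ satisfy $3-m\le j\le0$. Hence Lemma 10 with $i=1$ gives $\bv z-\bv y\in\inter P$ for all $\bv y\in Y$. Since $\bv z=\bv v'+\frac12\bv g_{m+1}$, the same lemma with $i=m+1$ gives this for all $\bv y\in Y'$.

Suppose that $\bv y\in Y\cap Y'$. Then $\pi(\bv v-\bv y)$ and $\pi(\bv v'-\bv y)$ are the ends of a chord of $Q$ which passes through the interior and is a translate of the edge $\pi(F_1)$. The length of the chords in this direction is a concave function, and it takes this same value at the two extreme positions. It must then be constant, so $Q$ is a parallelogram. This contradicts $m\ge4$. Thus $Y\cap Y'=\emptyset$.

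Consequently, the tiles with $\bv z$ in their interior have total weight at least $2s\delta$. The tile $P+\bv o$ has $\bv z$ on its boundary and has weight at least $\delta$. Applying (3) at $\bv z$ to the directions that point into $P$, we obtain $1\ge(2s+1)\delta$. \done

\medskip
In the plane, the identities (6) put the orthogonal set inside a lattice, much as they do for spectra in \cite{ikt,gl17}.

\stat{Lemma 13}{If $n=2$ and $m\ge4$, then $\delta\le1/\tau^*(P)$ or $\delta\le\frac16$.}

\pf Let $P$ be centred at $\bv o$, with vertices $\bv c_1,\ldots,\bv c_{2m}$ in cyclic order. Put $\bv g_j=\bv c_{j+1}-\bv c_j$ and $\bv t_j=\bv c_{j+1}+\bv c_j$, so that $F_j=-F_j+\bv t_j$. The equation $\sigma_{F_j}(\xi)=\sigma_{-F_j}(\xi)$ holds if and only if
$$\langle\xi,\bv t_j\rangle\in\Z\quad\text{or}\quad\langle\xi,\bv g_j\rangle\in\Z\setminus\{0\}.\eqno(11)$$
Take $\Gamma$ from Lemma 8 and translate it so that $\bv o\in\Gamma$. Then (11) holds on $\Gamma-\Gamma$ for every $j$. Define
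$$L=\{\bv x:\ \langle\lambda,\bv x\rangle\in\Z\text{ for all }\lambda\in\Gamma\}.$$

For each $j$ we have $\bv t_j\in L$ or $\bv g_j\in L$. Otherwise there would be $\lambda,\lambda'\in\Gamma$ with $\langle\lambda,\bv t_j\rangle\notin\Z$ and $\langle\lambda',\bv g_j\rangle\notin\Z$. By (11), $\langle\lambda,\bv g_j\rangle$ and $\langle\lambda',\bv t_j\rangle$ would be integers, and $\lambda-\lambda'$ would violate (11).

The group $L$ is discrete, because $\Gamma$ has positive density and so spans the plane. It has rank two, because it contains two of $\bv t_1,\ldots,\bv t_m$ or two of $\bv g_1,\ldots,\bv g_m$. Thus $L$ is a lattice and $\Gamma\subset L^*$.

Let $J=\{j:\ 1\le j\le m,\ \bv t_j\notin L\}$. For $j\in J$ we have $\bv g_j\in L$, so $L^*\cap\bv g_j^\perp=\Z\eta_j$ for a primitive vector $\eta_j\in L^*$. Let $p_j$ be the order of $\langle\eta_j,\bv t_j\rangle$ in $\mathbb R/\Z$. By (11), two points of $\Gamma$ on a line parallel to $\eta_j$ differ by $k\eta_j$, where $k\langle\eta_j,\bv t_j\rangle\in\Z$. A square of side $r$ meets $O(r)$ lattice lines of this direction. Since $d(\Gamma)>0$, it follows that $p_j$ is finite and
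$$\delta\vol(P)\le d(\Gamma)\le d(L^*)/p_j=\det(L)/p_j.\eqno(12)$$
There are two cases.

\medskip\noindent
{\bf Case 1.} {\it At most one $j\in J$ has $p_j\ge2$.} If there is no such index, let $M=L^*$. If there is one, extend $\eta_j$ to a basis $\eta_j,\eta'$ of $L^*$ and let $M=\Z p_j\eta_j+\Z\eta'$. In both situations $d(M)\ge\delta\vol(P)$, and every $\xi\in M$ satisfies (11) for all indices. By (5), $\sigma_P$ vanishes on $M\setminus\{\bv o\}$. So $M$ is an orthogonal set, and $P+M^*$ is a lattice tiling of multiplicity $\vol(P)/d(M)\le1/\delta$. Hence $\delta\le1/\tau^*(P)$.

\medskip\noindent
{\bf Case 2.} {\it At least two $j\in J$ have $p_j\ge2$.} By (12), it suffices to show that $\vol(P)\ge3\det(L)$. For this it is enough to find in $P$ a translate of the sum of three segments given by pairwise independent vectors of $L$. Recall that $P$ is a translate of $\sum_{j=1}^m[\bv o,\bv g_j]$.

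If $\card J\ge3$, we take three of the vectors $\bv g_j$, $j\in J$. Let $\card J=2$. If two cyclically consecutive indices $i,i+1$ lie outside $J$, then
$$\bv g_i+\bv g_{i+1}=\bv t_{i+1}-\bv t_i\in L.$$
This vector is parallel to no edge of $P$, and we take it together with the two vectors $\bv g_j$, $j\in J$. If there are no such indices, then $m=4$ and we may assume $J=\{2,4\}$. But then
$$\bv t_4=\bv g_1+\bv g_2+\bv g_3=\bv t_3-\bv t_1-\bv g_2\in L,$$
contrary to $4\in J$. Therefore $\delta\le\frac16$ in this case. \done

\medskip
We prove Theorem 4 first, since the other three rest on it.

\medskip\noindent
{\bf Proof of Theorem 4.} By Lemmas 7 and 8, $K$ is a centrally symmetric polytope with centrally symmetric facets. Lemmas 11 and 12 apply to every orthogonal set of positive density. Taking the supremum over these sets gives the two bounds. \done

\medskip\noindent
{\bf Proof of Theorem 1.} By Theorem 4, every belt satisfies $\lfloor m/2\rfloor<2$, so it has four or six facets. By Lemma 2, $K$ is a parallelohedron. \done

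\medskip\noindent
{\bf Proof of Theorem 2.} If $n=3$, then $K$ is a zonotope by Theorem 4 and Lemma 3. For a zonotope, Theorem 4 gives $2\lfloor m/2\rfloor-1<3$ for every belt. Hence $m\le3$, and Lemma 2 applies. \done

\medskip\noindent
{\bf Proof of Theorem 3.} Suppose that $\rho(K)>\frac16$ and that $K$ is neither a parallelogram nor a centrally symmetric hexagon. By Theorem 4, $K$ is a centrally symmetric $2m$-gon with $m\ge4$. Lemma 13 gives $\rho(K)\le1/\tau^*(K)$, and by (1) equality holds. Thus $\tau^*(K)<6$, and Lemma 4 yields $\tau^*(K)=5$ and $\rho(K)=\frac15$. Conversely, if $\tau^*(K)=5$, then $K$ is not a parallelohedron and $\rho(K)\ge\frac15$ by (1). So $\rho(K)=\frac15$ by what was just shown. \done

\bigskip
Two questions remain open. By Theorem 4, for zonotopes the first one concerns only belts of eight or ten facets.

\medskip\noindent
{\bf Problem 1.} For $n\ge3$, is every convex body with $\rho(K)>\frac15$ a parallelohedron?

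\medskip\noindent
{\bf Problem 2.} For which convex bodies does equality hold in (1)?

\end{document}
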